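\documentclass[11pt]{article}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{mainA}{Theorem~\ref{thm:domains}}
\newtheorem*{mainB}{Theorem~\ref{thm:planes}}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\ssm}{\smallsetminus}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\noindent{\Large\bfseries Exotic quasiconformally homogeneous plane domains}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract.}
We construct a continuum of pairwise inequivalent quasiconformally homogeneous domains in the Riemann sphere, none of which is quasiconformally equivalent to a regular cover of a closed orbifold. The construction also settles which topological surfaces carry such exotic structures. The domains are modelled on geodesic planes of non-integer dimension that are bi-Lipschitz homogeneous and admit a quasi-inversion. These planes disprove a conjecture of Freeman and Le Donne.

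\section{Introduction}

A Riemann surface is called \emph{quasiconformally homogeneous}, or \emph{QCH}, when for some $K$ its $K$-quasiconformal self-maps carry every point to every other. Gehring and Palka \cite{GP} began the study of this property for domains in the sphere, and their examples with complicated topology came from Kleinian groups. In dimension at least three, groups explain everything: a hyperbolic manifold is QCH exactly when it regularly covers a closed orbifold \cite{BCMT}. Finding the corresponding description for surfaces is one of the two main problems in the survey \cite{BCT}.

A hyperbolic QCH surface is \emph{exotic} if it is not quasiconformally equivalent to a regular cover of a closed hyperbolic orbifold. Basmajian and Vlamis \cite{BV} showed that only four topological types need to be considered. They proved that one of them, the ladder, carries no exotic structure. A second, the Loch Ness monster, carries one by work of Bonfert-Taylor, Canary, Souto and Taylor \cite{BCST}. This leaves the Cantor tree, which is the case of plane domains, and the blooming Cantor tree. Our main theorem deals with both.

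\begin{mainA}
There is $Q_0\in(2,3)$ and, for each $Q\in(2,Q_0)$, a QCH domain $X_Q$ in the Riemann sphere, homeomorphic to the Cantor tree, such that in the hyperbolic metric no two of the $X_Q$ are quasi-isometric and none is quasi-isometric to a locally finite vertex-transitive graph. In particular, the $X_Q$ are exotic and pairwise quasiconformally inequivalent. There is a family of QCH blooming Cantor trees with the same properties.
\end{mainA}

Consequently, \emph{the topological surfaces that carry an exotic QCH structure are exactly the Loch Ness monster, the Cantor tree and the blooming Cantor tree.}

The examples of \cite{BCST} are thickenings of vertex-transitive graphs that are not quasi-isometric to Cayley graphs. No such graph is quasi-isometric to a planar graph \cite{Mac}, so plane domains need a different source of homogeneity. We start from the plane with holes that Basmajian, Parlier and Vlamis \cite{BPV} used to produce a QCH surface with no bounded pants decomposition. Their holes lie on a lattice. Ours are spread out according to a singular measure, and the resulting large scale geometry is described by the second theorem.

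\begin{mainB}
There is $Q_0\in(2,3)$ such that for each $Q\in(2,Q_0)$ there is a proper, geodesic, Ahlfors $Q$-regular metric $d$ on $\C$, inducing the usual topology, with the following properties.
\begin{enumerate}[(i)]
\item Any point can be sent to any other by a uniformly bi-Lipschitz self-map.
\item There is a self-homeomorphism $\iota$ of $\C\ssm\{0\}$ with $d(\iota z,\iota w)\asymp \dfrac{d(z,w)}{d(0,z)\,d(0,w)}$.
\item Any ordered triple of distinct points of $\C\cup\{\infty\}$ can be sent to any other by a homeomorphism that changes $d$-cross-ratios by a uniformly bounded factor.
\end{enumerate}
\end{mainB}

Freeman and Le Donne \cite[Conjecture 1.1]{FL} conjectured that a connected, locally compact metric space satisfying (i) and (ii) is bi-Lipschitz equivalent to the punctured boundary of a rank one symmetric space, with its visual metric raised to a power at most $1$. For a topological plane this would be a power of the Euclidean metric. Such a metric either has dimension $2$ or has no non-constant rectifiable curves, so the conjecture is false. For the same reason, (iii) gives a negative answer to their question \cite[Question 1.10]{FL} of whether a three-point homogeneous sphere must be bi-Lipschitz equivalent to a snowflake of the round one. Bi-Lipschitz homogeneous geodesic surfaces were studied by Le Donne \cite{LD1,LD2}, and rigidity holds when the maps belong to a Lie group or to a uniformly bi-Lipschitz group \cite{LD2,Fr}.

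The measure we use is the product of two Bernoulli measures. Small rectangles can be mapped to each other with exact control of this measure, even when their shapes differ. Starting from a smooth map, we insert thin regions on which it is replaced by such product maps. The insertions let us adjust the size of the derivative everywhere else, and this compensates for the irregularity of the measure. After infinitely many rounds the inserted regions have full measure. The procedure is a form of convex integration, and the idea of reaching mutually incompatible gradients through nested laminates comes from that theory \cite{MS,Kir}. It needs the measure to be close to Lebesgue measure at each scale, and we do not know whether every $Q>2$ can occur.

\subsection*{Outline}
Section~\ref{sec:prelim} introduces the measure and collects elementary facts. Section~\ref{sec:correct} contains the main tool, which corrects a map so that it nearly preserves the measure. We apply it in Section~\ref{sec:planes} to prove Theorem~\ref{thm:planes}. In Section~\ref{sec:domains} we glue planes with holes together and prove Theorem~\ref{thm:domains}.

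\section{Preliminaries}\label{sec:prelim}

We write $z=(x,y)$ for points of $\C$ and $B(z,r)$ for closed Euclidean disks. For an open set $\Omega\ne\C$, put $r_\Omega(z)=\dist(z,\C\ssm\Omega)$. The notation $a\lesssim b$ means $a\le Cb$, and $a\asymp b$ means $a\lesssim b\lesssim a$. We write $a\approx b$ when the constants are absolute. A metric space is Ahlfors $Q$-regular if it has a measure giving mass $\asymp R^Q$ to every ball of radius $R$.

Besides removability of points and analytic arcs, we use the following standard facts about a $K$-quasiconformal homeomorphism $f$.
\begin{enumerate}[(Q1)]
\item If $f\colon\C\to\C$, then $f$ is quasisymmetric, with control depending only on $K$. In particular, $f(B(z,|z-w|))$ lies between two disks about $f(z)$ with radii comparable to $|f(z)-f(w)|$ \cite[Chapter 11]{Hei}.
\item If $f\colon\Omega\to\Omega'$ is a map between proper open subsets of $\C$, then $f(B(z,\kappa r_\Omega(z)))\subset B(f(z),r_{\Omega'}(f(z))/10)$ for some $\kappa=\kappa(K)\le1/10$ \cite[Theorem 18.1]{Vai}.
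\item Let $f\colon\C\to\C$, and let $D$ and $D^*\subset f(D)$ be round disks with $\diam D^*\ge c\diam f(D)$. Then $f$ can be changed inside $2D$ to a $K'(K,c)$-quasiconformal map that sends $D$ onto $D^*$ by a map $z\mapsto az+b$ with $a>0$. This is the quantitative annulus theorem; see \cite{TV}.
\item If $f$ is a map between hyperbolic surfaces, then it is a quasi-isometry; see \cite{BCMT}.
\end{enumerate}

A \emph{triadic interval} has the form $[k3^n,(k+1)3^n]$ with $k,n\in\Z$. Fix $p\in[0.3,1/3]$ and put $q=1-2p$. Let $\nu$ be the even measure on $\R$ with $\nu[0,1]=1$ for which each triadic interval divides its mass among its thirds in the ratio $p:q:p$. Set
\[
\mu=\nu\times\nu,\qquad \bar\nu(I)=\frac{\nu(I)}{|I|},\qquad \theta(z,r)=\bar\nu[x-r,x+r]\;\bar\nu[y-r,y+r].
\]
The measure $\mu$ is invariant under reflection in the axes and the diagonals, and $\mu(3E)=p^{-2}\mu(E)$. When $p$ is close to $1/3$, densities change slowly with position and scale.

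\begin{lemma}\label{lem:slow}
For every $\Lambda\ge1$, the following holds for all $p$ close enough to $1/3$. If $I,I'$ are intervals with $\diam(I\cup I')\le\Lambda\min(|I|,|I'|)$, then $\bar\nu(I)\le2\bar\nu(I')$.
\end{lemma}

\begin{proof}
Because the two outer thirds have equal weight, adjacent triadic intervals of the same length have masses within a factor $q/p$. Let $s=\min(|I|,|I'|)$. Cover $I\cup I'$ by two adjacent triadic intervals of equal length at most $3\Lambda s$, and subdivide them $n$ times, where $3^n\ge300\Lambda$. The pieces have length at most $s/100$, and their densities agree within a factor $(q/p)^{n+1}$. Hence $\bar\nu(I)/\bar\nu(I')\le\frac{102}{98}(q/p)^{n+1}$.
\end{proof}

In particular $\mu$ is doubling. It therefore satisfies the Lebesgue density theorem, and there is $c>0$ such that
\begin{equation}\label{eq:reverse}
\mu(B')\lesssim(\diam B'/\diam B)^c\,\mu(B)\quad\text{for all disks }B'\subset B;
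\end{equation}
see \cite[Chapters 1 and 13]{Hei}.

An increasing homeomorphism $h$ between intervals is \emph{triadic} if its domain is tiled by triadic intervals, called \emph{pieces}, each of which is mapped affinely onto a triadic interval. On a piece $I$, such a map multiplies $\nu$ by a constant. Thus
\begin{equation}\label{eq:match}
\frac{\bar\nu(hE)}{\bar\nu(E)}=\frac{\bar\nu(hI)}{\bar\nu(I)}\quad\text{for every interval }E\subset I,
\end{equation}
however short $E$ is.

\begin{lemma}\label{lem:approx}
Let $a\le b$ and $l$ be integer powers of $3$, and let $g$ be a $C^1$ function on a compact interval with $a\le g'\le b$. Then there is a triadic map $h$, with slopes in $\{a,b\}$ and pieces of length $al/b$, such that $|h-g|\le bl$ on that interval.
\end{lemma}

\begin{proof}
Extend $g$ affinely. Start at a point of $l\Z$ to the left of the interval, and let $h$ take there a nearest value to $g$ in $al\Z$. On each successive interval of length $l$, use slope $b$ if $h\le g$ at its left end, and slope $a$ otherwise. This preserves the bound $|h-g|\le bl$. The values of $h$ on $l\Z$ stay in $al\Z$, so each triadic interval of length $al/b$ has triadic image.
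\end{proof}

The \emph{entries} of a map $f=(u,v)$ are the four functions
\[
(e_1,e_2,e_3,e_4)=(u_x,\,-u_y,\,v_x,\,v_y).
\]
The Jacobian is $e_1e_4+e_2e_3$. A rotation by an acute angle has positive entries.

\begin{lemma}\label{lem:monotone}
Let $f$ be Lipschitz on a disk. Suppose that at almost every point its entries lie in $[0,M]$ and satisfy $e_1,e_4\ge m$ or $e_2,e_3\ge m$, where $m>0$. Then
\[
\frac{m^2}{8M}|z-w|\le|f(z)-f(w)|\le2M|z-w|.
\]
\end{lemma}

\begin{proof}
Consider the matrices whose entries lie in $[0,M]$ and satisfy $e_i+e_j\ge m$ for $i\in\{1,4\}$ and $j\in\{2,3\}$. They form a compact convex set containing the values of $Df$. By mollifying and integrating along a segment, $f(z)-f(w)=A(z-w)$ for some $A$ in this set. Now $\|A\|\le2M$. Also $\det A\ge m^2/4$, since if $e_1$ or $e_4$ is less than $m/2$, then $e_2,e_3\ge m/2$.
\end{proof}

\section{Correcting a map to preserve the measure}\label{sec:correct}

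In this section we show that a map with positive entries, which respects $\mu$ at the scale of the distance to the boundary, can be corrected to respect $\mu$ at all scales. We first explain how to lower a single entry (Lemma~\ref{lem:lower}) and then iterate (Proposition~\ref{prop:correct}). The weights in the next definition are needed only for the quasi-inversion.

\begin{defn}
A \emph{weighted set} is an open set $\Omega\ne\C$ with a continuous function $\omega>0$ such that $1/10\le\omega(w)/\omega(z)\le10$ whenever $|w-z|\le r_\Omega(z)/2$. Its open subsets are weighted by restriction. The \emph{scale} of a locally bi-Lipschitz homeomorphism $f\colon(\Omega,\omega)\to(\Omega',\omega')$ is the function
\[
\sigma(z)=\left(\frac{\omega(z)\,\theta\big(z,r_\Omega(z)\big)}{\omega'(f(z))\,\theta\big(f(z),r_{\Omega'}(f(z))\big)}\right)^{1/2}.
\]
A \emph{type} is a list $J=(J_1,J_2,J_3,J_4)$ of compact intervals in $(0,\infty)$. The map $f$ \emph{has type $J$} if $e_k/\sigma\in J_k$ almost everywhere, for each $k$. If all four intervals equal $I$, we speak of type $I$.
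\end{defn}

So $\sigma$ is the factor by which $f$ ought to stretch in order to carry $\omega\mu$ to $\omega'\mu$. The definition has two kinds of symmetry, in which the sets and weights are reflected along with the map. First, replacing $f$ by $(-u,v)(y,x)$ or by $(v,u)(x,-y)$ preserves the scale, and these operations permute the entries transitively. Second, the \emph{reflected inverse} $w\mapsto\overline{f^{-1}(\bar w)}$ has, at corresponding points,
\begin{equation}\label{eq:inverse}
\text{scale }\ \frac1\sigma\qquad\text{and entries }\ \frac{(e_4,e_2,e_3,e_1)}{e_1e_4+e_2e_3}.
\end{equation}

\begin{lemma}\label{lem:lower}
There is an absolute constant $C_0\ge2$ with the following property. Let $J$ be a type, let $k\in\{1,2,3,4\}$, and let $0<\lambda\le(\min J_k)/C_0$. Put
\[
\tilde J_k=[\lambda/C_0,\,C_0\lambda],\qquad \tilde J_j=[(\min J_j)/C_0,\ C_0\max J_j]\quad(j\ne k).
\]
Then there are $K$ and $p_0<1/3$, depending only on $J$ and $\lambda$, such that the following holds for $p\ge p_0$. Given $f\colon\Omega\to\Omega'$ of type $J$ and $z_0\in\Omega$, there are a locally bi-Lipschitz $K$-quasiconformal homeomorphism $\tilde f\colon\Omega\to\Omega'$ with $\tilde f(z_0)=f(z_0)$, and a relatively closed set $W\subset\Omega$ not containing $z_0$, such that:
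\begin{enumerate}[(a)]
\item $|\tilde f-f|\le\frac1{10}r_{\Omega'}\circ f$ and $\|D\tilde f\|\le K\|Df\|$ almost everywhere, and likewise for the inverse maps;
\item for each $z\in\Omega$, the set $W\cap B(z,r_\Omega(z)/2)$ contains a disk of radius $r_\Omega(z)/K$, and likewise for $\tilde f(W)$ in $\Omega'$;
\item $K^{-1}\int_E\omega\,d\mu\le\int_{\tilde f(E)}\omega'\,d\mu\le K\int_E\omega\,d\mu$ for all Borel sets $E\subset W$;
\item the restriction $\tilde f\colon\Omega\ssm W\to\Omega'\ssm\tilde f(W)$ has type $\tilde J$, with respect to its own scale.
\end{enumerate}
\end{lemma}

\begin{proof}
By symmetry we may take $k=4$. Write $r=r_\Omega$ and $r'=r_{\Omega'}\circ f$. The constants in $\asymp$, $\lesssim$ and $O(\cdot)$ depend only on $J$ and $\lambda$. Lemma~\ref{lem:slow} will be used only with values of $\Lambda$ depending on $J$ and $\lambda$, and this determines $p_0$.

\smallskip
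\emph{Step 1: local estimates and smoothing.}
The dilatation of $f$ is bounded in terms of $J$. Take $\kappa$ from (Q2) and put $B_z=B(z,\kappa r(z))$. Lemma~\ref{lem:slow} gives $\sigma\approx\sigma(z)$ on $B_z$. By Lemma~\ref{lem:monotone}, $f$ multiplies distances in $B_z$ by a factor $\asymp\sigma(z)$. Hence $\sigma r\lesssim r'$, and the same reasoning for the reflected inverse gives
\[
r'\asymp\sigma r.
\]
We can therefore fix $\gamma=\gamma(J)\le1/10$ such that
\begin{equation}\label{eq:gamma}
|f(w)-f(z)|>3\gamma r'(z)\quad\text{for all }w\in\partial B_z.
\end{equation}

Choose a Whitney cover of $\Omega$, with centers $z_i=(x_i,y_i)$ and radii $\rho_i=\kappa r(z_i)/10$ for $i\ge1$. We require that the disks $B(z_i,\rho_i/2)$ cover $\Omega$ and that each $B_{z_i}$ meets at most $N$ others, with $N$ absolute. Let $(\chi_i)$ be a smooth partition of unity with $\chi_i$ supported in $B(z_i,\rho_i)$ and $|D^n\chi_i|\lesssim\rho_i^{-n}$ for $n=1,2$. Put $\sigma_i=\sigma(z_i)$.

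Let $f_i$ be the mollification of $f$ at scale $\eta\rho_i$. If $z_0\in B(z_i,\rho_i)$, add a constant so that $f_i(z_0)=f(z_0)$. Then $|f_i-f|\lesssim\eta\sigma r$ on $B(z_i,\rho_i)$. The smooth map $g=(g_1,g_2)=\sum\chi_if_i$ has derivative $\sum\chi_iDf_i+O(\eta)\sigma$. Fix $\eta=\eta(J)$ small. Then
\[
g(z_0)=f(z_0),\qquad |g-f|\le\gamma r'/2,\qquad |D^2g|\lesssim\sigma/r,
\]
and the $j$-th entry of $g$ lies in $\sigma\cdot[(\min J_j)/C_1,C_1\max J_j]$, with $C_1$ absolute.

\smallskip
\emph{Step 2: lowering the entry, at the cost of jumps.}
Let $\eps>0$ be small; until it is fixed, constants do not depend on it. Choose powers of two $\eps_i\in[2^{-N-1}\eps\rho_i,\eps\rho_i]$ such that $\eps_i\ne\eps_j$ whenever $i\neq j$ and $B_{z_i}$ meets $B_{z_j}$. Write $z_0=(x_0,y_0)$, and let $s_i$ be the $2\eps_i$-periodic function equal to $y-y_0$ for $|y-y_0|<\eps_i$. Define
\[
V=g_2-\sum_i\chi_i\,(\partial_yg_2-\lambda\sigma_i)\,s_i(y).
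\]
Then $V(z_0)=g_2(z_0)$ and $|V-g_2|\lesssim\eps\sigma r$. The function $V$ is smooth away from the \emph{slits}
\[
[x_i-\rho_i,x_i+\rho_i]\times\{y_*\},\qquad y_*\in y_0+\eps_i(2\Z+1),\quad|y_*-y_i|\le\rho_i,
\]
and there it satisfies
\begin{equation}\label{eq:V}
V_x=\partial_xg_2+O(\eps)\sigma,\qquad V_y=\lambda\sum\chi_i\sigma_i+O(\eps)\sigma.
\end{equation}

Odd multiples of distinct powers of two differ by at least the smaller power. So we can choose $t_i\approx\eps\rho_i$ such that the \emph{boxes}
\[
R=[x_i-3\rho_i,x_i+3\rho_i]\times[y_*-t_i,y_*+t_i]
\]
around the slits are pairwise disjoint and miss $z_0$. They form a locally finite family in $\Omega$. Let $V^\pm(x)$ be the limits of $V$ from above and below a slit. If $C_0$ is large enough, then $\partial_yg_2\ge2\lambda\sigma_i$ on $B_{z_i}$, and so
\begin{equation}\label{eq:jump}
V^+-V^-=2\eps_i\chi_i(\partial_yg_2-\lambda\sigma_i)\ge2\eps_i\chi_i\lambda\sigma_i\ge0.
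\end{equation}

\smallskip
\emph{Step 3: filling the jumps with product maps.}
Fix a box $R$. Let $\psi$ be a smooth function with values in $[0,1]$, supported in the interior of $R$, equal to $1$ on the slit, and with $|\nabla\psi|\lesssim1/t_i$. Apply Lemma~\ref{lem:approx} to $g_1(\cdot,y_*)$, with $a\approx\sigma_i\min J_1$, $b\approx\sigma_i\max J_1$ and $l\approx\eps t_i$. This gives a triadic map $h_1$. On $R$, put
\[
U=g_1+\psi\cdot\big(h_1(x)-g_1(x,y_*)\big).
\]
Then $U=h_1(x)$ on the slit. Since $|h_1-g_1(\cdot,y_*)|\lesssim\eps\sigma t_i$ and $|D^2g|\lesssim\sigma/r$, we have
\begin{equation}\label{eq:U}
U_x=(1-\psi)\,\partial_xg_1+\psi h_1'+O(\eps)\sigma,\qquad U_y=\partial_yg_1+O(\eps)\sigma.
\end{equation}

Next choose powers of three $M\approx\eps^{-2}\sigma_i$ and $\tau\approx\sigma_i\rho_i$. Let $h_2(y)=My+n\tau$, where $n\in\Z$ is chosen so that $|V-h_2(y_*)|\lesssim\sigma_i\rho_i$ on $R$. This map is triadic, with pieces of length $\tau/M\approx\eps^2\rho_i$. Define
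\[
\Phi(x,y)=\left(x,\ y+\psi\cdot\frac{V-h_2(y_*)}{M}\right),
\]
\[
W_R=\{(x,y):|x-x_i|\le\rho_i,\ V^-(x)\le h_2(y)\le V^+(x)\}.
\]
The map $\Phi$ is the identity near $\partial R$, and $D\Phi=\mathrm{Id}+O(\eps)$ off the slit. Along a vertical line, its second coordinate is increasing, and at the slit it jumps from $h_2^{-1}(V^-)$ to $h_2^{-1}(V^+)$. Thus $\Phi$ maps the complement of the slit in $R$ homeomorphically onto $R\ssm W_R$. Set
\[
\tilde f=\begin{cases}(h_1(x),h_2(y))&\text{on }W_R,\\ (U,V)\circ\Phi^{-1}&\text{on }R\ssm W_R,\\ (g_1,V)&\text{outside the boxes,}\end{cases}
\]
and let $W=\bigcup_RW_R$. The formulas agree along their common boundaries, which are made of Lipschitz graphs. So $\tilde f$ is locally Lipschitz. Moreover $\tilde f(z_0)=f(z_0)$ and $|\tilde f-g|\lesssim\eps\sigma r$.

For any $z\in\Omega$ there is an $i$ with $\chi_i(z)\ge1/(N+1)$. A slit of index $i$ passes within $\eps\rho_i$ of $z$, and there $V^+-V^-\gtrsim\eps\sigma r$ by \eqref{eq:jump}. The graphs of $h_2^{-1}\circ V^\pm$ have slope $O(\eps^2)$. So for small $\eps$,
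\begin{equation}\label{eq:fat}
W\cap B_z\ \text{ contains a disk of radius }\gtrsim\eps^3r(z).
\end{equation}

Now fix $\eps=\eps(J,\lambda)$ so small that $|\tilde f-f|\le\gamma r'$ and that the errors in \eqref{eq:V}, \eqref{eq:U} and $D\Phi$ are absorbed. With $C_2$ absolute, the entries of $\tilde f$ then satisfy
\begin{equation}\label{eq:entries}
\frac{\min J_j}{C_2}\le\frac{\tilde e_j}\sigma\le C_2\max J_j\quad(j\le3),\qquad \frac\lambda{C_2}\le\frac{\tilde e_4}\sigma\le C_2\lambda
\end{equation}
almost everywhere off $W$. Almost everywhere on $W$ the entries are $(h_1',0,0,h_2')$, with $h_1'\asymp h_2'\asymp\sigma$. By Lemma~\ref{lem:monotone}, $\tilde f$ multiplies distances in each $B_z$ by a factor $\asymp\sigma(z)$.

If $\tilde f(z)=\tilde f(w)$, then $|f(z)-f(w)|\le3\gamma r'(z)$. By \eqref{eq:gamma} this puts $w$ in $B_z$, so $w=z$. Also, \eqref{eq:gamma} and a winding number argument show that $f(z)\in\tilde f(B_z)$. Hence $\tilde f$ is a homeomorphism onto $\Omega'$, and $\tilde f^{-1}(f(z))\in B_z$. This gives the bound on the dilatation and (a). Statement (b) follows from \eqref{eq:fat}.

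\smallskip
\emph{Step 4: the measure and the new scale.}
Let $z\in\Omega$ and $\zeta\in W\cap B_z$. Then $\zeta\in I_1\times I_2$, where $I_1$ and $I_2$ are pieces of the maps $h_1,h_2$ of its box. These pieces have length $\asymp r(z)$, and their images have length $\asymp r'(z)$. Lemma~\ref{lem:slow} gives
\begin{equation}\label{eq:ratio}
\frac{\bar\nu(I_1)\,\bar\nu(I_2)}{\bar\nu(h_1I_1)\,\bar\nu(h_2I_2)}\approx\frac{\theta(z,r(z))}{\theta(f(z),r'(z))}=\sigma(z)^2\,\frac{\omega'(f(z))}{\omega(z)}.
\end{equation}
On $I_1\times I_2$, the map $(h_1,h_2)$ multiplies $\mu$ by $h_1'h_2'$ divided by the left side of \eqref{eq:ratio}. This factor is $\asymp\omega(z)/\omega'(f(z))$, which proves (c).

Finally, let $z\in\Omega\ssm W$. Put $s=r_{\Omega\ssm W}(z)$ and $s'=r_{\Omega'\ssm\tilde f(W)}(\tilde f(z))$. By \eqref{eq:fat}, $s=|z-\zeta|$ for some $\zeta\in W\cap B_z$, and the distance estimate on $B_z$ gives $s'\asymp\sigma(z)s$. With $I_1,I_2$ as above, choose intervals $E_j\subset I_j$ of length $\asymp s$ such that $\zeta\in E_1\times E_2$. By Lemma~\ref{lem:slow} and \eqref{eq:match},
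\[
\frac{\theta(z,s)}{\theta(\tilde f(z),s')}\approx\frac{\bar\nu(E_1)\,\bar\nu(E_2)}{\bar\nu(h_1E_1)\,\bar\nu(h_2E_2)}=\frac{\bar\nu(I_1)\,\bar\nu(I_2)}{\bar\nu(h_1I_1)\,\bar\nu(h_2I_2)}.
\]
Since $\omega'(\tilde f(z))\approx\omega'(f(z))$, comparison with \eqref{eq:ratio} shows that the scale of the restricted map is $\approx\sigma$. The constant here is absolute, because the factor in Lemma~\ref{lem:slow} is $2$ whatever $\Lambda$ is. Now (d) follows from \eqref{eq:entries}.
\end{proof}

The lemma can only lower entries. To raise them, we apply it to the inverse map.

\begin{proposition}\label{prop:correct}
For every $L\ge1$ there are $K$ and $p_0<1/3$ such that the following holds for $p\ge p_0$. Let $f_0\colon\Omega\to\Omega'$ have type $[1/L,L]$, and let $z_0\in\Omega$. Then there is a $K$-quasiconformal homeomorphism $f\colon\Omega\to\Omega'$ with $f(z_0)=f_0(z_0)$ and $|f-f_0|\le\frac12r_{\Omega'}\circ f_0$, such that
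\[
K^{-1}\int_E\omega\,d\mu\le\int_{f(E)}\omega'\,d\mu\le K\int_E\omega\,d\mu\quad\text{for all Borel sets }E\subset\Omega.
\]
\end{proposition}

\begin{proof}
Let $\lambda=C_0^{-9}/L$. Apply Lemma~\ref{lem:lower} with this $\lambda$ and with $k=1,2,3,4$ in turn, each time to the restriction produced by the previous application. This is allowed whenever the initial intervals lie above $C_0^4\lambda$. The last restriction has type $J_*=[C_0^{-4}\lambda,C_0^4\lambda]$. By \eqref{eq:inverse}, its reflected inverse has type
\[
\left[\frac{C_0^{-12}}{2\lambda},\ \frac{C_0^{12}}{2\lambda}\right],
\]
and this interval again lies above $C_0^4\lambda$. Four more applications bring the reflected inverse to type $J_*$. We invert again and continue forever, always keeping the marked point and its image. Only eight types are ever fed into the lemma, so one $K$ and one $p_0$ serve for all steps.

Undo the reflections and inversions. We obtain open sets $\Omega=\Omega_0\supset\Omega_1\supset\cdots$ and $\Omega'=\Omega_0'\supset\Omega_1'\supset\cdots$, and bijections $f_j\colon\Omega\to\Omega'$ with $f_j(\Omega_j)=\Omega_j'$ and $f_{j+1}=f_j$ off $\Omega_j$. Conclusions (a)--(c) of the lemma are symmetric under inversion, so they hold at each step with $W=\Omega_j\ssm\Omega_{j+1}$.

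Suppose $f_j$ is locally bi-Lipschitz. By (a), the difference $f_{j+1}-f_j$ is continuous on $\Omega$, and its derivative on $\Omega_j$ is bounded on compact subsets of $\Omega$. As it vanishes off $\Omega_j$, it is locally Lipschitz, with zero derivative almost everywhere off $\Omega_j$. The same holds for the inverses. By induction, every $f_j$ with $j\ge1$ is locally bi-Lipschitz and $K$-quasiconformal.

By (b), $r_{\Omega_j'}\le2^{-j}r_{\Omega'}$. So (a) gives $|f_{j+1}-f_j|\le\frac1{10}2^{-j}\,r_{\Omega'}\circ f_j$. Hence $f_j$ converges locally uniformly to a map $f$ with $|f-f_0|\le\frac12r_{\Omega'}\circ f_0$. The inverses converge in the same way. Thus $f$ is a $K$-quasiconformal homeomorphism onto $\Omega'$.

On $\Omega_j\ssm\Omega_{j+1}$ we have $f=f_{j+1}$, and (c) gives the required estimate there. By (b), neither $\bigcap\Omega_j$ nor $\bigcap\Omega_j'$ contains a $\mu$-density point of itself. Both sets are therefore $\mu$-null.
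\end{proof}

\section{Homogeneous planes of non-integer dimension}\label{sec:planes}

We apply Proposition~\ref{prop:correct} twice, first to rotations and then to a substitute for the logarithm. The resulting maps force a power of the measure to behave like a geodesic metric. Throughout, $p$ is close enough to $1/3$ for these two applications, and constants may depend on $p$.

\subsection{Moving pairs of points}

Put $\ell(z,w)=\mu\big(B(\tfrac{z+w}2,|z-w|)\big)$. Since $\mu$ is doubling,
\begin{equation}\label{eq:quasi}
\ell(z,w)\lesssim\max\{\ell(z,\zeta),\ell(\zeta,w)\}.
\end{equation}
Define $\beta$ by $3^\beta=p^{-2}$. Then $\ell(3z,3w)=3^\beta\ell(z,w)$ and $\ell(0,z)\asymp|z|^\beta$.

\begin{proposition}\label{prop:pairs}
For all $z\ne w$ there is a uniformly quasiconformal map $f\colon\C\to\C$ such that $f(z)=0$, the point $f(w)$ is a power of $3$, and $\mu(f(E))\asymp\mu(E)$ for all Borel sets $E$. The map $f$ changes $\ell$ by a uniformly bounded factor.
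\end{proposition}

\begin{proof}
Let $\Omega=\Omega'=\C\ssm\{\zeta\}$, with weight $1$. Let $f_0(\xi)=\zeta+a(\xi-\zeta)$, where $1/3\le|a|\le3$ and $\pi/6\le\arg a\le\pi/3$. By Lemma~\ref{lem:slow} its scale lies in $[1/2,2]$, so it has type $[1/12,12]$. Proposition~\ref{prop:correct} gives a uniformly quasiconformal map of $\C$ that changes $\mu$ by a bounded factor, fixes $\zeta$, and agrees with $f_0$ at one more prescribed point.

If $z\ne0$, then a rotation by $\pi/4$ about a suitable center takes $z$ to $0$. So one such map sends $z$ to $0$. Twelve more, with $\zeta=0$, move the image of $w$ to a power of $3$, because the sum of twelve admissible angles can be anything in $[2\pi,4\pi]$. The last assertion follows from (Q1) and doubling.
\end{proof}

\subsection{A quasi-inversion}

The derivative of an inversion winds around the origin, so its entries cannot all stay positive. We instead work in four sectors, whose boundary rays are sent to lines along which the measure looks the same.

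\begin{proposition}\label{prop:inversion}
There is a self-homeomorphism $\iota$ of $\C\ssm\{0\}$ such that
\[
\ell(\iota z,\iota w)\asymp\frac{\ell(z,w)}{\ell(0,z)\,\ell(0,w)}.
\]
\end{proposition}

\begin{proof}
Consider the sector and the strip
\[
\Omega=\{|y|<x\},\quad\omega(z)=|z|^{-\beta},\qquad\Omega'=\{(u,v):|v-u|<2\},\quad\omega'(w)=1/\theta(w,1).
\]
Both are weighted sets. Define $h\colon(0,\infty)\to\R$ by $h(x)=3^{1-n}x+6n$ on $[3^n,3^{n+1}]$. On that interval the maps $h\pm1$ are triadic, with pieces of length $3^{n-1}$ whose images have length $1$. Let
\[
f_0(x,y)=\big(h(x)-y/x,\ h(x)+y/x\big).
\]
This is a homeomorphism $\Omega\to\Omega'$. Since $3\le xh'(x)\le9$, its entries lie in $[1/x,10/x]$.

To compute its scale at $z$, put $r=r_\Omega(z)=(x-|y|)/\sqrt2$. Then $r_{\Omega'}(f_0(z))=2r/x$. Let $I$ be a piece containing $x$, and let $E\subset I$ be an interval containing $x$ of length $\approx r$. As $\nu$ is even, Lemma~\ref{lem:slow} gives $\theta(z,r)\approx\bar\nu(E)^2$. Together with \eqref{eq:match}, it also gives
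\[
\theta(f_0(z),2r/x)\approx\bar\nu(hE-1)\,\bar\nu(hE+1)\approx\frac{\bar\nu(E)^2}{\bar\nu(I)^2}\,\theta(f_0(z),1).
\]
Since $\nu(I)\approx x^{\beta/2}$, we get $\sigma^2\approx x^{-\beta}\bar\nu(I)^2\approx x^{-2}$. So $f_0$ has type $[1/L,L]$ for an absolute $L$.

Let $f$ be the map given by Proposition~\ref{prop:correct}. It satisfies $|f-f_0|\le1$ and has the same values as $f_0$ on the two open boundary rays. The reflection $\varrho(u,v)=(-v,-u)$ preserves $\Omega'$ and $\omega'\mu$. Put $\iota=f^{-1}\circ\varrho\circ f$. On the rays, $\iota(x,\pm x)=(x^*,\pm x^*)$, where $h(x^*)=-h(x)$. So the rule $\iota(iz)=i\,\iota(z)$ extends $\iota$ to an orientation-reversing quasiconformal self-map of $\C\ssm\{0\}$.

Since $h(x)=6\log_3x+O(1)$, we have $|\iota z|\asymp1/|z|$. Also $\iota$ changes $|z|^{-\beta}\mu$ by a bounded factor, so
\[
\mu(\iota E)\asymp\int_E|z|^{-2\beta}\,d\mu.
\]
The map $\varphi=1/\bar\iota$ extends quasiconformally to $\C$, with $|\varphi(z)|\asymp|z|$.

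Suppose $|w|\le|z|$, and let $c>0$ be a small constant. If $|z-w|\le c|z|$, then (Q1) applied to $\varphi$ gives
\[
\ell(\iota z,\iota w)\asymp\mu\big(\iota B(z,|z-w|)\big)\asymp|z|^{-2\beta}\ell(z,w).
\]
Otherwise $\ell(z,w)\asymp|z|^\beta$ and $|\varphi(z)-\varphi(w)|\asymp|z|$. Then $|\iota z-\iota w|\asymp1/|w|\asymp|\iota w|$, so $\ell(\iota z,\iota w)\asymp|w|^{-\beta}$. In both cases this is the claimed estimate.
\end{proof}

\subsection{The geodesic metric}

We define the metric by counting steps of small mass. Metrics built from chains in this spirit are studied in \cite{Kig}. Here homogeneity provides the estimates directly.

\begin{proposition}\label{prop:metric}
There are a number $Q=Q(p)$ and a proper geodesic metric $d$ on $\C$ with $d\asymp\ell^{1/Q}$. The function $Q(p)$ is continuous, $Q(1/3)=2$, and $Q(p)>2$ for $p<1/3$.
\end{proposition}

\begin{proof}
Let $N_\eps(z,w)$ be the least number of steps in a chain from $z$ to $w$ whose consecutive points satisfy $\ell\le\eps$. Cutting each step into boundedly many equal parts and using \eqref{eq:reverse} gives $N_{\eps/2}\lesssim N_\eps$. Put $F(t)=N_{1/t}(0,1)$. By Proposition~\ref{prop:pairs} and scaling by powers of $3$,
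\begin{equation}\label{eq:N}
N_\eps(z,w)\asymp F\big(\ell(z,w)/\eps\big)\qquad(z\ne w).
\end{equation}

We claim that $F(st)\asymp F(s)F(t)$ for $s,t\ge1$. For the upper bound, use \eqref{eq:N} to refine each step of a chain realizing $F(s)$. For the lower bound, take a chain realizing $F(st)$ and cut it into stretches. End a stretch as soon as $\ell$ from its starting point exceeds $1/s$, or when the chain ends. By \eqref{eq:quasi}, the endpoints of each stretch satisfy $\ell\lesssim1/s$. So there are $\gtrsim F(s)$ stretches, and by \eqref{eq:N} all but the last have $\gtrsim F(t)$ steps. If there is only one stretch, then $F(s)\lesssim1$ and we use $F(st)\ge F(t)$. This proves the claim.

Since $F$ is monotone, Fekete's lemma now gives $F(t)\asymp t^\alpha$ for $t\ge1$ and some $\alpha\ge0$. By \eqref{eq:quasi}, $F$ is unbounded, so $\alpha>0$. Therefore
\[
\eps^\alpha N_\eps(z,w)\asymp\max\{\ell(z,w),\eps\}^\alpha\qquad(z\ne w).
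\]
Let $d$ be the limit of the metrics $\eps^\alpha N_\eps$, for $\eps=1/n$, along a non-principal ultrafilter. Then $d\asymp\ell^\alpha$, so $d$ is a proper metric inducing the usual topology. The middle points of optimal chains from $z$ to $w$ stay bounded, and by the last display their ultralimit is a $d$-midpoint of $z$ and $w$. Thus $d$ is geodesic. Set $Q=1/\alpha$.

For $p=1/3$, the measure $\mu$ is Lebesgue measure and $Q=2$. In general, divide $[0,1]\subset\C$ into its $3^n$ triadic intervals $I$ of length $3^{-n}$. The triangle inequality gives
\[
d(0,1)\lesssim\sum_I\big(p^n\nu(I)\big)^\alpha=\big(2p^{2\alpha}+(pq)^\alpha\big)^n.
\]
Hence $2p^{2\alpha}+(pq)^\alpha\ge1$. If $p<1/3$, then $2p+\sqrt{pq}<2p+q=1$, which forces $\alpha<1/2$.

Finally, let $p'$ be a second parameter, and put $\gamma=\min\{\log p'/\log p,\ \log q'/\log q\}$. Then $\nu'(I)\le\nu(I)^\gamma$ for triadic $I\subset[0,1]$. So $d'\lesssim d^{\gamma\alpha'/\alpha}$ on the unit square. A non-constant $d$-geodesic cannot have $d'$-length zero, so $\gamma\alpha'\le\alpha$. The roles of $p$ and $p'$ can be exchanged, and $\gamma\to1$ as $p'\to p$. This proves continuity.
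\end{proof}

By doubling, a $d$-ball of radius $R$ has $\mu$-measure $\asymp R^Q$. The maps of Proposition~\ref{prop:pairs} are uniformly bi-Lipschitz for $d$. These maps, the map $\iota$ and the dilations by powers of $3$ all change $d$-cross-ratios by a bounded factor. Given a triple, we can send its first point to $0$ and then to $\infty$, and afterwards send the other two to $0$ and $1$. With the intermediate value theorem applied to $Q(p)$, we have proved:

\begin{theorem}\label{thm:planes}
There is $Q_0\in(2,3)$ such that for each $Q\in(2,Q_0)$ there is a proper, geodesic, Ahlfors $Q$-regular metric $d$ on $\C$, inducing the usual topology, with the following properties.
\begin{enumerate}[(i)]
\item Any point can be sent to any other by a uniformly bi-Lipschitz self-map.
\item There is a self-homeomorphism $\iota$ of $\C\ssm\{0\}$ with $d(\iota z,\iota w)\asymp \dfrac{d(z,w)}{d(0,z)\,d(0,w)}$.
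\item Any ordered triple of distinct points of $\C\cup\{\infty\}$ can be sent to any other by a homeomorphism that changes $d$-cross-ratios by a uniformly bounded factor.
\end{enumerate}
\end{theorem}

\section{Trees of planes and exotic QCH surfaces}\label{sec:domains}

For each $Q\in(2,Q_0)$, fix a parameter $p$ with $Q(p)=Q$, and write $d_Q$ for the metric. We make about one hole in the plane per unit of $\mu$-mass, and glue copies of the result along a tree. The maps of Proposition~\ref{prop:pairs} preserve the number of holes in a region only up to a bounded factor. We therefore join the planes by connectors that can be merged, a device parallel to the one Papasoglu and Whyte use for free products \cite{PW}.

\subsection{The connectors}

Every boundary circle of a bordered Riemann surface will carry a positively oriented analytic parametrization. We glue two circles by $e^{it}\mapsto e^{-it}$. A \emph{rooted} surface has one distinguished boundary circle. Two rooted surfaces are \emph{equivalent}, written $F\sim F'$, if a quasiconformal homeomorphism between them respects the roots and all the parametrizations. Such homeomorphisms can be glued along boundary circles with no increase in dilatation.

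Fix a compact bordered Riemann surface $P$ of genus $0$ or $1$, with four boundary circles labelled $0,1,2,3$. Color the edges of the trivalent tree so that each vertex meets the colors $1,2,3$. Take a copy of $P$ for each vertex, and glue circle $k$ to circle $k$ along each edge of color $k$. Call the result $T$. The color-preserving automorphisms of the tree act conformally on $T$ and transitively on its boundary circles. So we may regard $T$ as rooted at any one of them.

Let $F+F'$ be obtained by attaching $F$ and $F'$, along their roots, to two cuffs of a fixed pair of pants. The third cuff is the new root. Compact surfaces of the same topological type are diffeomorphic, with any prescribed matching of their parametrized boundary circles. Hence $+$ is commutative and associative up to equivalence.

\begin{lemma}\label{lem:merge}
$T+T\sim T$.
\end{lemma}

\begin{proof}
We use the Eilenberg swindle. Write $[F]$ for the infinite sum $F+(F+(F+\cdots))$. Then
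\[
[F+F']\sim F+[F'+F]\sim F+[F+F'],
\]
since each equivalence is assembled from copies of finitely many diffeomorphisms of compact surfaces.

Let $A$ be one side of a gluing circle in $T$. All such sides are equivalent, as we see by matching their copies of $P$. Let $H$ be an annulus, and let $G$ have one boundary circle and the same genus as $P$. Following a ray in the tree shows that $A\sim[G+H+A]$. Therefore $G+A\sim A$ and $A+A\sim A$. Finally, $T\sim G+A+A+A\sim A$.
\end{proof}

\subsection{Planes with holes}

\begin{defn}
An \emph{$m$-pattern} is a family $\mathcal D$ of round disks $D\subset\C$ such that the disks $2D$ are pairwise disjoint, $1/m\le\mu(D)\le m$, and every round disk of mass at least $m$ contains a member of $\mathcal D$. For $D_0\in\mathcal D$, we form a rooted surface $Z(\mathcal D,D_0)$ as follows. Remove the interiors of all the disks, and parametrize the boundary of $B(c,\rho)$ by $c+\rho e^{-it}$. Take $\partial D_0$ as the root, and attach a copy of $T$ to every other circle.
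\end{defn}

Let $\mathcal S_M$ be the tiling of $\C$ by the maximal triadic squares of mass at most $M$. Each of its squares has mass greater than $p^2M$. By doubling and \eqref{eq:reverse}, squares that touch have comparable sizes.

\begin{lemma}\label{lem:patterns}
Any two surfaces $Z(\mathcal D,D_0)$ and $Z(\mathcal D',D_0')$ built from $m$-patterns are equivalent, with dilatation bounded in terms of $m$ and $p$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:pairs}, some uniformly quasiconformal map $f$, which changes $\mu$ by a bounded factor, sends the center of $D_0$ to the center $c$ of $D_0'$. By (Q1) and doubling, we can choose $M=M(m,p)$ so that each square of $\mathcal S_M$ contains at least two of the sets $f(D)$, $D\in\mathcal D$, and at least two disks of $\mathcal D'$. Fix a square $S_0\in\mathcal S_M$ containing $c$.

For each $D\in\mathcal D$, choose a square $S$ containing the image of its center, taking $S_0$ for $D_0$. By (Q1), there is a round disk $D^*$ with $2D^*\subset f(D)\cap S$ and $\diam D^*\asymp\diam f(D)\asymp\diam S$. Applying (Q3) in each $2D$ shows that $Z(\mathcal D,D_0)$ is uniformly equivalent to the surface built from the disks $D^*$. Treat $\mathcal D'$ in the same way, with the identity in place of $f$.

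In both surfaces, each square now contains boundedly many disks, at least one of which carries a copy of $T$. The root lies in $S_0$. Up to scaling and translation, the configurations of disks in a square range over a compact family. So a uniformly quasiconformal map, equal to the identity on the boundary of the square, moves them to a standard position depending only on their number. By Lemma~\ref{lem:merge}, we can then replace the copies of $T$ in each square by a single copy in standard position. After this, the two surfaces are the same.
\end{proof}

Let $\mathcal D$ consist of the disks concentric with the squares of $\mathcal S_1$, with radius one fifth of the side. This is an $m$-pattern for some $m$. Let $Y$ be the plane with the interiors of these disks removed.

Start with a copy of $T$. Attach a copy of $Y$, along any of its circles, to each boundary circle. Then attach a copy of $T$ to each new boundary circle, and continue alternately. The union is a Riemann surface $X_Q$ without boundary.

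Every neighborhood of an end of $X_Q$ contains an entire copy of $T$ and everything beyond it, so no end is isolated. If $P$ has genus $1$, all ends are non-planar and $X_Q$ is a blooming Cantor tree \cite{Ric}. If $P$ has genus $0$, then $X_Q$ is a Cantor tree, and by Koebe's uniformization theorem for planar surfaces it is a domain in the sphere.

The \emph{cells} of $X_Q$ are the copies of $P$ and the one-holed squares in the copies of $Y$. For each $n$, there are only finitely many possibilities, up to conformal isomorphism, for the arrangement of the cells within $n$ steps of a given cell.

\begin{proposition}\label{prop:qch}
The surface $X_Q$ is QCH.
\end{proposition}

\begin{proof}
Seen from any copy of $T$, the surface $X_Q$ is built in generations, by attaching a surface $Z(\mathcal D,D)$ along its root to every available boundary circle. Given two copies of $P$, there is a conformal map between the copies of $T$ containing them that restricts to their canonical identification. Extend it one generation at a time, using Lemma~\ref{lem:patterns}. Each extension is made on a new piece, so the result is a uniformly quasiconformal self-map of $X_Q$.

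Fix a base point inside $P$. Any point of $X_Q$ can be pushed to the base point of its own cell or of an adjacent copy of $P$, by a diffeomorphism supported nearby. There are finitely many local arrangements, so by compactness this can be done with bounded dilatation, as in \cite[Lemma 3.2]{GP}.
\end{proof}

\subsection{Large scale geometry}

We give $X_Q$ its hyperbolic metric. The next lemma shows that the planes can be recognized from the coarse geometry.

\begin{lemma}\label{lem:coarse}
The copies of $Y$ in $X_Q$ are uniformly quasi-isometric to $(\C,d_Q)$, and each bounded set meets finitely many of them. The image of any quasi-isometric embedding $(\C,d_{Q'})\to X_Q$ lies within distance $R$ of one copy of $Y$, where $R$ depends only on $X_Q$, $Q'$ and the constants of the embedding.
\end{lemma}

\begin{proof}
Give $P$ a fixed conformal metric, and give each square the Euclidean metric in which it has side $1$. By the Schwarz lemma and the finiteness of local arrangements, the hyperbolic metric is at most a constant times this reference metric. In a chart, the hyperbolic density $\rho$ is thus bounded and satisfies $\Delta\log\rho=\rho^2$. If it were very small at some point, Harnack's inequality would make it small on a whole nearby copy of $P$. There would then be two short non-commuting loops at one point, contradicting the Margulis lemma. So the two metrics are bi-Lipschitz equivalent, and $X_Q$ is quasi-isometric to the adjacency graph of its cells.

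In that graph, a copy of $Y$ is joined to the rest by separating edges, so it is isometrically embedded. The squares of $\mathcal S_1$ have bounded $d_Q$-diameter, and each unit $d_Q$-ball meets boundedly many of them. Since $d_Q$ is geodesic, their adjacency graph is quasi-isometric to $(\C,d_Q)$. This proves the first assertion.

The gluing circles have bounded diameter. They are the edges of a tree whose vertices are the copies of $Y$ and $P$. Given a quasi-isometric embedding and a gluing circle, the points mapped near the circle lie in a round disk of bounded $d_{Q'}$-diameter. The complement of this disk is connected, so it is mapped to one side of the circle. Hence the whole image is within a bounded distance $R$ of that side. Orient the edge toward it.

There is no infinite directed ray, since the corresponding sides would leave every bounded set. So some vertex has all its edges pointing inward, and the image is within distance $R$ of that piece. The image is unbounded, so the piece is a copy of $Y$.
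\end{proof}

We use the theorem of Trofimov \cite{Tro}, which rests on Gromov's theorem, in combination with the Bass--Guivarc'h formula: if a connected, locally finite, vertex-transitive graph has polynomial growth, then its balls of radius $n$ have $\asymp n^k$ vertices for an integer $k$.

\begin{proposition}\label{prop:exotic}
If $Q\ne Q'$, then $X_Q$ and $X_{Q'}$ are not quasi-isometric. No $X_Q$ is quasi-isometric to a locally finite vertex-transitive graph.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:coarse}, a quasi-isometry $X_{Q'}\to X_Q$ gives a quasi-isometric embedding of $(\C,d_{Q'})$ in $(\C,d_Q)$. Comparing the growth of balls gives $Q'\le Q$, and by symmetry $Q=Q'$.

Now suppose that $X_Q$ is quasi-isometric to a locally finite vertex-transitive graph $\Gamma$. Call the images in $\Gamma$ of the copies of $Y$ \emph{planes}. No plane lies in a bounded neighborhood of another. Applying Lemma~\ref{lem:coarse} to an automorphism and to its inverse, we see that it carries each plane to within uniformly bounded Hausdorff distance of a unique plane. This defines an action of $\operatorname{Aut}\Gamma$ on the set of planes.

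Fix a plane $\Pi$, a vertex $o\in\Pi$, and the stabilizer $\Sigma$ of $\Pi$. The orbit $\Sigma o$ lies in a bounded neighborhood of $\Pi$. For each vertex $y\in\Pi$, choose an automorphism $g_y$ with $g_y(y)=o$. The plane $g_y\cdot\Pi$ passes within bounded distance of $o$, so it has finitely many possible values. If $g_y\cdot\Pi=g_{y'}\cdot\Pi$, then $g_{y'}^{-1}g_y\in\Sigma$ sends $y$ to $y'$. Thus $\Pi$ is contained in finitely many $\Sigma$-orbits, and $\Sigma o$ is at finite Hausdorff distance from $\Pi$.

Join two points of $\Sigma o$ when their distance is below a large constant. This gives a connected, locally finite, vertex-transitive graph quasi-isometric to the geodesic space $(\C,d_Q)$. Its balls of radius $n$ have $\asymp n^Q$ vertices. This is impossible, since $2<Q<3$.
\end{proof}

A regular cover of a closed hyperbolic orbifold is quasi-isometric to a Cayley graph of its deck group. So (Q4) and Propositions~\ref{prop:qch} and~\ref{prop:exotic} give the main theorem.

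\begin{theorem}\label{thm:domains}
There is $Q_0\in(2,3)$ and, for each $Q\in(2,Q_0)$, a QCH domain $X_Q$ in the Riemann sphere, homeomorphic to the Cantor tree, such that in the hyperbolic metric no two of the $X_Q$ are quasi-isometric and none is quasi-isometric to a locally finite vertex-transitive graph. In particular, the $X_Q$ are exotic and pairwise quasiconformally inequivalent. There is a family of QCH blooming Cantor trees with the same properties.
\end{theorem}

Like the QCH surface of \cite{BPV}, the domains $X_Q$ have no bounded pants decomposition, since one would make them quasi-isometric to the trivalent tree.

\end{document}
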